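\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\F{{\cal F}}
\def\ind{{\bf 1}}

\begin{document}
\title{Sharp bounds on fluctuations for internal DLA\\ with uniform starting points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In internal diffusion limited aggregation with uniform starting points, each
random walk starts from a uniformly chosen site of the current cluster of $\Z^d$,
and the first vacant site it meets is added to the cluster. Benjamini,
Duminil-Copin, Kozma and Lucas proved that the cluster is asymptotically a ball,
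with an error at most $r^{1-\theta}$ at radius $r$, and left open the true order
of this error.

We find this order in every dimension $d\ge2$. Almost surely, for all large $r$,
the inner and outer errors are both of order $\log r$ when $d=2$, and both of order
$\sqrt{\log r}$ when $d\ge3$. We also show that the center of mass converges when
$d\ge3$, and has Gaussian fluctuations of order $\sqrt{\log r}$ in the plane.
\end{abstract}

\section{Introduction}
We determine the order of the inner and outer errors for internal diffusion
limited aggregation with uniform starting points (uIDLA). This growth model on
$\Z^d$, $d\ge2$, was introduced in \cite{BDKL}. Set $x_1=0$ and $A_1=\{0\}$. Given
$A_n$, start a simple random walk from a uniformly chosen site of $A_n$, let
$x_{n+1}$ be the first site it visits outside $A_n$, and set
\[
A_{n+1}=A_n\cup\{x_{n+1}\}.
\]
The walk, stopped at $x_{n+1}$, is called an explorer. It is \emph{born} at its
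starting site and \emph{settles} at $x_{n+1}$. Let $\omega$ be the volume of the
Euclidean unit ball, and let $r_n=(n/\omega)^{1/d}$. The inner and outer errors are
\[
\delta_I(n)=r_n-\min\{\|x\|:x\notin A_n\},\qquad
\delta_O(n)=\max\{\|x\|:x\in A_n\}-r_n .
\]
They will be compared with
\[
\varphi(r)=\log r\quad\text{if }d=2,\qquad
\varphi(r)=\sqrt{\log r}\quad\text{if }d\ge3 .
\]

In classical internal DLA, all explorers are born at the origin. For that model,
Lawler, Bramson and Griffeath \cite{LBG} obtained the spherical limit shape, and
Lawler \cite{L95} obtained a first rate. Errors at most of order $\varphi$ are due
to Jerison, Levine and Sheffield \cite{JLS1,JLS2} and to Asselah and Gaudilli\`ere
\cite{AG1,AG2} (see also \cite{AG4}). In \cite{AG3}, the latter authors showed that
for $d\ge3$ the inner error is infinitely often of order $\varphi$, and that long
tentacles form when deep holes are absent.

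Much less is known for uIDLA. There, the source is the cluster itself, so a
fluctuation influences where later explorers are born, and explorers can be born at
the tip of a tentacle. To our knowledge, no lower bound has been proved, and the
best upper bound is the following form of \cite[Theorem 1.1]{BDKL}.

\begin{theorem}[Benjamini, Duminil-Copin, Kozma, Lucas]\label{th-old}
There is $\theta=\theta(d)\in(0,1)$ such that almost surely, for $n$ large enough,
$\max(\delta_I(n),\delta_O(n))\le r_n^{1-\theta}$.
\end{theorem}

The authors of \cite{BDKL} point out that their method cannot be expected to give
the true order. They predict fluctuations slightly stronger than those of the
classical model, and report a shift of the center of mass in simulations. Bounding
the fluctuations is listed again as an open problem in \cite{Sil}. Our two main
results solve this problem. The first says that holes and tentacles are no longer
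than $\varphi$, up to a constant.

\begin{theorem}\label{th-upper}
For each $d\ge2$ there is $\beta_d<\infty$ such that almost surely
\[
\limsup_{n\to\infty}\frac{\delta_I(n)}{\varphi(r_n)}\le\beta_d,
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac{\delta_O(n)}{\varphi(r_n)}\le\beta_d .
\]
\end{theorem}

The second says that errors of this size are present on both sides, at all large
times.

\begin{theorem}\label{th-lower}
For each $d\ge2$ there is $\alpha_d>0$ such that almost surely
\[
\liminf_{n\to\infty}\frac{\delta_I(n)}{\varphi(r_n)}\ge\alpha_d,
\qquad\text{and}\qquad
\liminf_{n\to\infty}\frac{\delta_O(n)}{\varphi(r_n)}\ge\alpha_d .
\]
\end{theorem}

\begin{remark}
For $d\ge3$, Theorem~\ref{th-lower} rests on the main idea of \cite{AG3}. One sends
a Poisson wave of walks, so that disjoint families of trajectories are independent.
A hole or a tentacle then costs the exponential of a squared length, and
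polynomially many attempts pay for it. (This idea is adapted to centrally excited
walks in \cite{BNPS}.) Here the wave is a time window for Poisson clocks attached to
the sites, and we do not use the abelian property. We make all the attempts within
one wave, which gives bounds at all large times. We also price a tentacle by the
number of vacant sites on its way, which gives a bound on $\delta_O$ with no
alternative involving $\delta_I$. In the plane we again use one last wave and many
attempts, but each attempt is an exponential martingale which collects fluctuations
over many scales.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{th-upper} borrows from \cite{JLS1,JLS2} the use of
harmonic functions with a pole near the boundary, and the exclusion of thin
tentacles. Two changes are needed. The sum of a harmonic function over the cluster
is no longer a martingale, but its \emph{average} is one, and this accounts exactly
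for the influence of the cluster on the source. Also, the tentacle estimate must
allow for explorers born inside the tentacle.
\end{remark}

The same averages give a side result on the macroscopic modes. For a function $f$
on $\Z^d$, write $\bar f_n=\frac1n\sum_{x\in A_n}f(x)$.

\begin{proposition}\label{prop-modes}
Let $p$ be a polynomial of degree $k\ge1$ which is discrete harmonic on $\Z^d$. Let
$v_p$ be the mean, over the unit sphere, of the square of its homogeneous part of
degree $k$.
\begin{itemize}
\item[(i)] If $2k<d$, then $\bar p_n$ converges almost surely.
\item[(ii)] If $2k=d$, then $\bar p_n/\sqrt{\log n}$ converges in law to
${\cal N}(0,v_p/\omega)$.
\item[(iii)] If $2k>d$, then $\sqrt n\,r_n^{-k}\,\bar p_n$ converges in law to
${\cal N}\big(0,d\,v_p/(2k-d)\big)$.
\end{itemize}
\end{proposition}

\begin{remark}
Take $k=1$. The center of mass of $A_n$ converges almost surely when $d\ge3$. When
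$d=2$, after division by $\sqrt{\log(n)/2\pi}$, it converges in law to a standard
Gaussian vector. For the classical model, the variance corresponding to (iii) has
$2k+d$ in place of $2k-d$ \cite{JLS3}. Thus each mode does fluctuate more in uIDLA,
as foreseen in \cite{BDKL}, although the worst errors obey the same upper bounds.
\end{remark}

Section~\ref{sec-pre} collects notation and tools, and Section~\ref{sec-upper}
proves Theorem~\ref{th-upper}. For $d\ge3$, the two halves of
Theorem~\ref{th-lower} are proved in Sections~\ref{sec-outer} and~\ref{sec-inner}.
The planar case is in Section~\ref{sec-plane}, and
Proposition~\ref{prop-modes} is proved in Section~\ref{sec-modes}.

\section{Notation and Prerequisites}\label{sec-pre}
We write $B(x,r)=\{y\in\Z^d:\|y-x\|<r\}$ and $B_r=B(0,r)$, so that
$|B_r|=\omega r^d+O(r^{d-1})$. The boundary $\partial B_r$ consists of the sites
outside $B_r$ with a neighbor in $B_r$. The simple random walk $S$ started at $x$
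has law $\P_x$, and $\tau_\rho$ is its exit time from $B_\rho$. The Laplacian
$\Delta f(x)$ is the mean of $f$ over the neighbors of $x$, minus $f(x)$. We set
$\F_n=\sigma(x_1,\dots,x_n)$ and
\[
V(r)=\varphi(r)^2/\log r ,
\]
which equals $\log r$ if $d=2$, and $1$ if $d\ge3$. The positive constants $c,C$
depend only on $d$ and may change from line to line.

\subsection{Poisson waves}\label{sec-waves}
Attach to each $x\in\Z^d$ an independent Poisson process of pairs (time, path), with
intensity $dt\otimes\P_x$. Start at time $0$ from the cluster $\{0\}$. When a point
attached to $x$ occurs, ignore it if $x$ is vacant. Otherwise use its path as an
explorer, which settles instantly. The successive clusters have the law of
$(A_n)$. Let $T_n$ be the time at which the cluster reaches size $n$. The variables
$T_{i+1}-T_i$ are independent exponentials of rate $i$, so for $n<n'$
\begin{equation}\label{clock}
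P\Big(\frac{n'-n}{2n'}\le T_{n'}-T_n\le\frac{2(n'-n)}{n}\Big)\ge1-2e^{-c(n'-n)} .
\end{equation}
The \emph{wave of duration $s$ after $T_n$} is the collection of all paths, used or
ignored, whose times lie in $(T_n,T_n+s]$. By the strong Markov property, it is a
Poisson process of paths with intensity $s\sum_x\P_x$, independent of $A_n$. In
particular, it puts independent Poisson numbers of paths in disjoint sets of
trajectories.

\subsection{On the Green function}
Let $\Gamma$ be the Green function of $\Z^d$ if $d\ge3$, and minus the potential
kernel if $d=2$. Then $\Delta\Gamma=-\ind_{\{0\}}$ and
\begin{equation}\label{asymp}
\Gamma(x)=\gamma(\|x\|)+O(\|x\|^{-d}),
\end{equation}
where $-\gamma'(t)$ is a positive multiple of $t^{1-d}$
\cite[Theorems 4.3.1 and 4.4.4]{LL}. We use the Harnack inequality and the
difference estimates for harmonic functions \cite[Section 6.3]{LL}. From the same
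section, for large $\rho$,
\begin{equation}\label{harm}
\P_x(S(\tau_\rho)=y)\ge c\rho^{1-d}\qquad(x\in B_{\rho/2},\ y\in\partial B_\rho).
\end{equation}

Let $G_\rho(x,y)$ be the mean number of visits to $y$ before $\tau_\rho$ under
$\P_x$. It is symmetric, and vanishes unless $x,y\in B_\rho$. We have
$G_\rho(y,0)=\Gamma(y)-\E_y\Gamma(S(\tau_\rho))$. With \eqref{asymp}, and the
minimum principle for $\|y\|<\rho/4$, this gives a constant $h_1$ such that
\begin{equation}\label{green0}
G_\rho(0,y)\ge c(\rho-\|y\|)\rho^{1-d}\qquad\text{if }\|y\|\le\rho-h_1 .
\end{equation}
The reverse inequality holds, with another constant, if moreover $\|y\|\ge\rho/2$.
For $t\ge1$, a walk at distance at most $t$ from the sphere of radius $\rho$ leaves
$B_\rho$ within $Ct^2$ steps with probability at least $c$. From this, and from the
martingale $\|S(j)\|^2-j$, we get for $x\in B_\rho$
\begin{equation}\label{times}
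\sum_{\|y\|\ge\rho-t}G_\rho(x,y)\le Ct^2,\qquad
\sum_yG_\rho(x,y)\le(\rho+1)^2-\|x\|^2 .
\end{equation}

We also need the divisible sandpile of Levine and Peres
\cite[Theorem 1.3 and Lemma 3.1]{LP}. There is a constant $a_0$ such that, for each
$s>0$, there are functions $w$ and $u\ge0$ on $\Z^d$, with $u=0$ outside
$B_{s+a_0}$, and
\begin{equation}\label{sand}
w=\omega s^d\ind_{\{0\}}+\Delta u,\qquad
\ind_{B_{s-a_0}}\le w\le\ind_{B_{s+a_0}} .
\end{equation}

Let $h_0\ge2h_1+2a_0$ be a large constant. A \emph{kernel} with radius $\rho$, pole
$\zeta\in\Z^d$ and depth $h=\rho-\|\zeta\|\in[h_0,\rho/2]$ is the function
\[
f(x)=\rho^{1-d}\,\frac{G_\rho(x,\zeta)}{G_\rho(0,\zeta)} .
\]
It is harmonic on $B_\rho\setminus\{\zeta\}$, subharmonic on
$\Z^d\setminus\{\zeta\}$, and $f(0)=\rho^{1-d}$. By \eqref{green0} and its reverse,
$f$ is within constant factors of $G_\rho(\cdot,\zeta)/h$. The next estimates are
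close to those of \cite[Section 2]{JLS2}. We prove them for all $d\ge2$.

\begin{lemma}\label{lem-kernel}
If $h_0$ is large enough, every kernel has the following properties.
\begin{itemize}
\item[(a)] $f(x)\le C(1+\|x-\zeta\|)^{1-d}$. Hence $\sum_xf(x)^2\le CV(\rho)$.
If $d\ge3$, we also have $f\le C/h$.
\item[(b)] $|f(x)-f(0)|\le C\|x\|\rho^{-d}$ for $x\in B_{\rho/8}$.
\item[(c)] $f\ge ch^{1-d}$ on $B(\zeta,h/2)$. For $4h\le t\le\rho/2$, we have
$f\ge ct^{1-d}$ on $B\big((\rho-t)\zeta/\|\zeta\|,\,t/4\big)$.
\item[(d)] For $0\le s\le\|\zeta\|-h_0$,
\[
\Big|\sum_{x\in B_s}f(x)-\omega s^df(0)\Big|\le C,
\qquad\text{and}\qquad\sum_{x\in\Z^d}f(x)\le\omega\rho^df(0)+C .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $e=\zeta/\|\zeta\|$ and $\zeta^*=\zeta+4he$. Write $\zeta^*=\sum_yq_yy$ as a
convex combination of the corners of a unit lattice cube, and let
$\Gamma^*(x)=\sum_yq_y\Gamma(x-y)$. This function is harmonic on $B_\rho$. For
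$\|x\|<\rho+1$ we have $\|x-\zeta^*\|\ge2h$, and \eqref{asymp} with Taylor's formula
gives
\[
\Gamma^*(x)=\gamma(\|x-\zeta^*\|)+O(\|x-\zeta^*\|^{-d}).
\]
Put $t=\|x-\zeta\|$. Since $(x-\zeta)\cdot e\le h+1$, we have
$t^2+h^2\le\|x-\zeta^*\|^2\le(t+4h)^2$. On $\partial B_\rho$ we have $t\ge h$, so
$\Gamma(x-\zeta)-\Gamma^*(x)\ge(ch^2-C)t^{-d}\ge0$ there. By the maximum principle,
for $x\in B_\rho$,
\begin{align*}
G_\rho(x,\zeta)&\le\Gamma(x-\zeta)-\Gamma^*(x)\\
&\le\gamma(1+t)-\gamma(t+4h)+C(1+t)^{1-d}\le Ch(1+t)^{1-d}.
\end{align*}
For $d\ge3$ we also have $G_\rho\le\Gamma(0)$.

(b) On $B_{\rho/3}$, the function $f$ is harmonic and at most $C\rho^{1-d}$. Apply
the difference estimates.

(c) The Green function increases with the domain. The first bound is thus
\eqref{green0} in the ball $B(\zeta,h)$. For the second, let $y$ be a site within
distance $\sqrt d$ of $(\rho-t)e$. The ball $B(y,t-\sqrt d)$ lies in $B_\rho$, and
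$\zeta$ is at depth at least $h/2$ in it. So \eqref{green0} gives
$G_\rho(y,\zeta)\ge cht^{1-d}$. Now apply Harnack's inequality in $B(y,t/2)$, which
does not contain $\zeta$.

(d) By \eqref{sand}, $\sum wf=\omega s^df(0)+\sum u\Delta f$. For the first bound,
use this with $s+a_0$ and $s-a_0$ in place of $s$ (the case $s\le a_0$ is
immediate). The last sum vanishes, and $s^{d-1}f(0)\le1$. For the second bound, use
it with $s=\rho-a_0$. Since $\Delta f\le0$ on $B_\rho$, the sum of $f$ over
$B_{\rho-2a_0}$ is at most $\omega\rho^df(0)$. The remaining shell contributes at
most $C$, by \eqref{times}.
\end{proof}

\subsection{On harmonic averages}
For any function $f$,
\begin{equation}\label{increment}
\bar f_{i+1}-\bar f_i=\frac{f(x_{i+1})-\bar f_i}{i+1}.
\end{equation}
If $f$ is harmonic on $A_i$, optional stopping and the uniform choice of the birth
site give $E[f(x_{i+1})\,|\,\F_i]=\bar f_i$. So \eqref{increment} has conditional
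mean zero. Its conditional mean is nonnegative if $f$ is subharmonic on $A_i$. Define
\[
\Phi_n(f)=\sum_{x\in A_n}\big(f(x)-f(0)\big)=n\big(\bar f_n-f(0)\big).
\]

\begin{lemma}\label{lem-conc}
There is $K=K(d)$ such that almost surely, for $n$ large enough, the following holds
for all kernels with integer radius $\rho\in[r_n/2,2r_n]$ and depth
$h\ge\varphi(r_n)$.
\begin{itemize}
\item[(i)] If $\zeta\notin A_n$, then $\Phi_n(f)\ge-K\varphi(r_n)$.
\item[(ii)] If $A_n\subset B_\rho\setminus\{\zeta\}$, then
$\Phi_n(f)\le K\varphi(r_n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let ${\cal G}_k$ be the event that $A_i\subset B_{2r_i}$ for all $i\ge k$. By
Theorem~\ref{th-old}, almost surely some ${\cal G}_k$ occurs. Fix $k$, a large $n$
and a kernel $f$. Write $r,\varphi,V$ for $r_n,\varphi(r_n),V(r_n)$.

We prove (i). Let $\sigma$ be the first $i\ge k$ such that $\zeta\in A_i$ or
$A_i\not\subset B_{2r_i}$, and let
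\[
D_{i+1}=n(\bar f_{i+1}-\bar f_i)\ind_{\{i<\sigma\}},\qquad k\le i<n .
\]
Then $E[D_{i+1}\,|\,\F_i]\ge0$. On ${\cal G}_k\cap\{\zeta\notin A_n\}$ we have
\[
\Phi_n(f)=n(\bar f_k-f(0))+\sum_{k\le i<n}D_{i+1}.
\]
Since $A_k\subset B_k$, Lemma~\ref{lem-kernel}(b) bounds the first term by $Ck$ in
absolute value. We split the sum at $n_1=\lfloor40^{-d}n\rfloor$.

For $i<\min(n_1,\sigma)$ we have $A_{i+1}\subset B_{2r_i+1}\subset B_{\rho/8}$. By
\eqref{increment} and Lemma~\ref{lem-kernel}(b), $|D_{i+1}|\le Ci^{1/d-1}$. The
squares of these bounds add up to at most $CV$. Azuma's inequality gives, for $t>0$,
\begin{equation}\label{early}
P\Big(\sum_{k\le i<n_1}D_{i+1}\le-t\varphi\Big)\le e^{-ct^2\varphi^2/V}=r^{-ct^2}.
\end{equation}

For $i\ge n_1$ we have $|D_{i+1}|\le C(f(x_{i+1})+\bar f_i)$. The sites $x_i$ are
distinct, and $(\bar f_i)^2\le i^{-1}\sum_xf(x)^2$. Hence, for every realization,
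\[
\sum_{n_1\le i<n}D_{i+1}^2\le C\sum_xf(x)^2\le CV .
\]
Let $\lambda=c\log(r)/\varphi$. This is $c$ if $d=2$, and at most $ch$ if $d\ge3$.
By Lemma~\ref{lem-kernel}(a), we can choose $c$ so that $\lambda|D_{i+1}|\le1/2$.
The product $\prod_{n_1\le i<n}(1-\lambda D_{i+1})$ is then positive, with mean at
most $1$. Since $1-y\ge e^{-y-y^2}$ for $|y|\le1/2$, Markov's inequality gives
\begin{equation}\label{late}
P\Big(\sum_{n_1\le i<n}D_{i+1}\le-t\varphi\Big)
\le e^{-\lambda t\varphi+C\lambda^2V}\le r^{C-ct}.
\end{equation}
Choose $t=t(d)$ such that \eqref{early} and \eqref{late} are at most $n^{-4}$. There
are at most $Cn^2$ kernels to consider at time $n$. By the Borel--Cantelli lemma,
(i) holds eventually with $K=3t$, almost surely on ${\cal G}_k$.

For (ii), let $\sigma$ also stop the process when $A_i\not\subset B_\rho$. The
$D_{i+1}$ now have conditional mean zero, and the same proof applies to $-D_{i+1}$.
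\end{proof}

\section{The upper bounds}\label{sec-upper}
In this section we prove Theorem~\ref{th-upper}. We treat the inner error first,
then exclude thin tentacles, and combine the two to treat the outer error.

\subsection{No deep holes}\label{sec-holes}
We work on the almost sure events of Theorem~\ref{th-old} and Lemma~\ref{lem-conc},
with $n$ large and $\varphi=\varphi(r_n)$. Suppose that $\delta_I(n)>\varphi+1$.
Take $\zeta\notin A_n$ with $\|\zeta\|=r_n-\delta_I(n)$, and let
$\rho=\lceil\|\zeta\|+\varphi\rceil$. Then $r_n/2\le\rho\le r_n$, and
Lemma~\ref{lem-conc}(i) applies to the corresponding kernel. Together with
Lemma~\ref{lem-kernel}(d), it gives
\[
-K\varphi\le\Phi_n(f)\le\omega(\rho^d-r_n^d)\rho^{1-d}+C\le-d\omega(r_n-\rho)+C .
\]
Since $\delta_I(n)\le r_n-\rho+\varphi+1$, we conclude that almost surely, for $n$
large enough,
\begin{equation}\label{inner-up}
\delta_I(n)\le C\varphi(r_n).
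\end{equation}

\subsection{No thin tentacles}
Let $Q(z,j)=\{x\in\Z^d:\|x-z\|_\infty\le j\}$. The next lemma is the counterpart for
uIDLA of \cite[Lemma A]{JLS1}, from which we take the idea of cutting a tentacle
into sparse blocks.

\begin{lemma}\label{lem-thin}
There are constants $b>0$ and $M<\infty$ such that almost surely, for $n$ large
enough, for all $z\in A_n$ with $\|z\|\ge r_n$ and all integers
$m\in[M\varphi(r_n),r_n^{1-\theta}]$,
\[
|A_n\cap Q(z,m)|>bm^d .
\]
\end{lemma}

\noindent\emph{Proof.} There are three steps. We show that a fixed fraction of the
sites of a tentacle are filled from outside. We then cut a thin tentacle into sparse
blocks, and show that too many crossings of these blocks would be needed.

\paragraph{Step 1: Few births in a tentacle.}
Call $Q(z,j)$ \emph{admissible} at time $n$ if $r_n\le\|z\|\le2r_n$ and
$0\le j\le r_n^{1-\theta}$. An \emph{immigrant} of a cube $Q$ is an explorer born
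outside $Q$ which settles in $Q$. We claim that there is $\kappa=\kappa(d)>0$ such
that almost surely, for large $n$, every admissible cube $Q$ satisfies
\begin{equation}\label{immig}
\#\{\text{immigrants of $Q$ up to time }n\}\ge\kappa|A_n\cap Q| .
\end{equation}
Let $\theta'=\theta/(2d)$ and $n'=\lfloor n-n^{1-\theta'}\rfloor$. Then
$r_n-r_{n'}\ge cr_n^{1-\theta/2}$. By Theorem~\ref{th-old}, for large $n$ the set
$A_{n'}$ meets no admissible cube.

Fix an admissible $Q$ and $1\le N\le n$. Count the indices $i\in[n',n)$ such that
$|A_i\cap Q|\le N$ and the next explorer is born in $Q$. Given the past, each index
is counted with probability at most $N/n'$. So for an integer $q\ge N/2$, the count
reaches $q$ with probability at most
\[
\binom{n-n'}{q}\Big(\frac N{n'}\Big)^q
\le\Big(\frac{e(n-n')N}{qn'}\Big)^q\le(Cn^{-\theta'})^q .
\]
Take $q=\lceil\max(q_0,N/2)\rceil$, with $q_0=5/\theta'$. There are at most $Cn^3$
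pairs $(Q,N)$, so the Borel--Cantelli lemma applies. Hence, eventually, whenever
$N=|A_n\cap Q|\ge1$, fewer than $\max(q_0,N/2)$ explorers have been born in $Q$.
There are then at least $N/2$ immigrants if $N\ge2q_0$. There is always at least
one, since the first explorer to settle in $Q$ is an immigrant. This proves
\eqref{immig} with $\kappa=1/(2q_0)$.

\paragraph{Step 2: Sparse blocks.}
Fix $\varepsilon=\varepsilon(d)\in(0,1)$ such that $|B_k|\ge2\varepsilon k^d$ for all
$k\ge1$, and $\varepsilon k^d<1$ for $k\le h_1+1$. Let $J\ge2$ be an integer, to be
chosen in Step 3 in terms of $d$ only. The constant $b$ is then taken small in terms
of $J$ and $d$.

Suppose that $z,m$ are as in the statement and $|A_n\cap Q(z,m)|\le bm^d$. By
\emph{shell $j$} we mean $\{x:\|x-z\|_\infty=j\}$. The set $A_n$ is connected, and
contains $z$ and $0\notin Q(z,m)$. So it meets each of the shells $0,\dots,m$. In
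particular $bm^d\ge1$.

Set $j_0=m$. As long as $j_{i-1}\ge m/2$, let $k_i$ be the least integer $k\ge1$
such that the shells $j_{i-1}-4k,\dots,j_{i-1}$ together contain at most
$\varepsilon k^d$ sites of $A_n$. For $k=k_i$, these shells form \emph{block $i$},
and we set $j_i=j_{i-1}-4k_i-1$. The integer
$k=\lceil(b/\varepsilon)^{1/d}m\rceil$ has the required property, and $4k+1\le m/4$
for small $b$. So the blocks are well defined. There are at most $m$ of them, and
$k_i>h_1+1$. By minimality of $k_i$, and since the blocks cover more than $m/2$
shells,
\begin{equation}\label{blocks}
\varepsilon(k_i/2)^d\le|A_n\cap\text{block }i|\le\varepsilon k_i^d,
\qquad\sum_ik_i\ge m/10 .
\end{equation}

We now discard some outer blocks. Let $U_a=\sum_{i\ge a}k_i^d$, which is zero when
$a$ exceeds the number of blocks. By \eqref{blocks}, $U_1\le Cbm^d$. Let $a$ be the
first of the integers $1,1+J,1+2J,\dots$ such that $U_{a+J}\ge U_a/2$. Then
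$U_{1+qJ}\le2^{-q}U_1$ whenever $1+qJ\le a$. Therefore, for small $b$,
\[
\sum_{i<a}k_i\le J\sum_{q\ge0}(2^{-q}U_1)^{1/d}\le CJb^{1/d}m\le m/20 .
\]
We keep the blocks $i\ge a$, and define
\begin{equation}\label{energy}
{\cal E}=\sum_{i\ge a}(i-a)k_i^d=\sum_{a'>a}U_{a'}\ge JU_{a+J}\ge\frac J2U_a .
\end{equation}
In particular $2{\cal E}\ge\sum_{i\ge a}(i-a+1)k_i^d$. By H\"older's inequality,
\[
\Big(\frac m{20}\Big)^d\le\Big(\sum_{i\ge a}k_i\Big)^d
\le2{\cal E}\Big(\sum_{q=1}^mq^{-1/(d-1)}\Big)^{d-1}.
\]
Thus ${\cal E}\ge c\psi(m)$, where $\psi(m)=m^2/\log m$ if $d=2$, and $\psi(m)=m^2$
if $d\ge3$.

\paragraph{Step 3: Too many crossings.}
Fix $z$, $m$ and a \emph{deterministic} family of consecutive blocks in $Q(z,m)$,
listed from the outside in, with widths $4k_i+1$ and $k_i>h_1$. There are at most
$2^{m+2}$ such families, and each determines a value of ${\cal E}$.

Follow the explorers step by step. An explorer which is not already in a trial
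begins a \emph{trial} when it stands on an occupied site $x$ of the middle shell of
a block $i$, provided this block contains at most $\varepsilon k_i^d$ occupied
sites. The trial ends when the explorer settles in $B(x,2k_i)$, in which case it is
\emph{absorbed}, or when it leaves this ball. The explorer stays in block $i$ during
the whole trial.

When the trial begins, $B(x,k_i)$ contains at least $\varepsilon k_i^d$ vacant
sites. By \eqref{green0}, a free walk from $x$ visits them on average at least
$ck_i^2$ times before leaving $B(x,2k_i)$. Given that it visits one of them, the
mean number of such visits is at most $Ck_i^2$, by \eqref{times}. So, given the past,
each trial is absorbed with probability at least some $p_0=p_0(d)>0$.

Now suppose that \eqref{immig} holds and that our family is the one kept in Step 2.
The cube strictly inside the middle shell of block $i$ is admissible, and contains
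all later blocks. Each of its immigrants visits an occupied site of that middle
shell, and so makes a trial in block $i$. By \eqref{immig} and \eqref{blocks}, the
number of trials up to time $n$ is at least
\[
\kappa\sum_{i\ge a}\sum_{i'>i}\varepsilon(k_{i'}/2)^d=\kappa'{\cal E},
\qquad\kappa'=2^{-d}\kappa\varepsilon .
\]
Each absorbed trial fills a site of a kept block. By \eqref{blocks} and
\eqref{energy}, at most $U_a\le2{\cal E}/J$ of these trials are absorbed. Choose
$J\ge4/(p_0\kappa')$. Then at most $p_0\kappa'{\cal E}/2$ of the first
$\lceil\kappa'{\cal E}\rceil$ trials are absorbed. For a deterministic family, the
Chernoff bound shows that this has probability at most
$\exp(-p_0\kappa'{\cal E}/8)$.

We sum over $z\in B_{2r_n}$, over $m$, and over the families with
${\cal E}\ge c\psi(m)$. The total is at most
\[
Cn\sum_{m\ge M\varphi(r_n)}2^me^{-c\psi(m)} .
\]
Here $\psi(m)/m\to\infty$, and $\psi(m)\ge M\log r_n$ if $M\ge1$. For large $M$ the
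total is summable in $n$, and the lemma follows.\qed

\subsection{No long tentacles}
Take $n$ large, on the almost sure events obtained so far. Let $\delta=\delta_O(n)$
and $\varphi=\varphi(r_n)$. We may assume that
$2\sqrt dM\varphi\le\delta\le r_n^{1-\theta}$. Choose $z\in A_n$ with
$\|z\|=r_n+\delta$, and a site $\zeta$ within distance $\sqrt d$ of
$(1+\delta/\|z\|)z$. Let $f$ be the kernel with pole $\zeta$ and radius
$\rho=\lceil\|\zeta\|+6\delta\rceil$. Then $A_n\subset B_\rho\setminus\{\zeta\}$, so
$\Phi_n(f)\le K\varphi$ by Lemma~\ref{lem-conc}(ii).

Let $m=\lfloor\delta/\sqrt d\rfloor$. The cube $Q(z,m)$ lies in $B(\zeta,h/2)$ and
outside $B_{r_n}$. By Lemmas~\ref{lem-kernel}(c) and~\ref{lem-thin}, the sum of $f$
over $A_n\cap Q(z,m)$ is at least $cbm^dh^{1-d}\ge c\delta$. By \eqref{inner-up},
$A_n$ also contains $B_s$ with $s=r_n-C\varphi$. Since $f\ge0$,
Lemma~\ref{lem-kernel}(d) gives
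\[
K\varphi\ge\Phi_n(f)\ge c\delta+\omega(s^d-r_n^d)\rho^{1-d}-C\ge c\delta-C\varphi .
\]
Hence $\delta\le C\varphi$, and Theorem~\ref{th-upper} is proved.\qed

\medskip
For the next three sections, $R$ is a large integer, and
\[
n_R=\lceil\omega R^d\rceil,\qquad L=2(\beta_d+1)\varphi(R).
\]
By Theorem~\ref{th-upper}, almost surely, for $R$ large enough,
\begin{equation}\label{sandwich}
B_{r_i-L}\subset A_i\subset B_{r_i+L}\qquad\text{whenever }R/2\le r_i\le2R .
\end{equation}

\section{The outer error}\label{sec-outer}
In this section $d\ge3$, and we prove the lower bound on $\delta_O$. Let
$\ell=\alpha\varphi(R)$, where $\alpha\le1$ will be chosen small. Let $n=n_R$,
$n'=n_{R+1}$ and $\rho=R-L$. We show that almost surely, for large $R$,
\begin{equation}\label{goal-outer}
A_{n'}\not\subset B_{R+\ell}.
\end{equation}
This suffices, since it gives $\delta_O(i)\ge\ell-3$ for $n_{R+1}\le i\le n_{R+2}$.
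If $A_n\not\subset B_{R+\ell}$, there is nothing to prove. In view of
\eqref{sandwich}, we may condition on $A_n$ and assume that
\begin{equation}\label{flat}
B_\rho\subset A_n\subset B_{R+\ell}.
\end{equation}

\paragraph{Step 1: Segments with few vacant sites.}
For $y\in\Z^{d-1}$ with $\|y\|\le R/2$, follow the half-line $\{(t,y):t\ge0\}$. Let
$\Lambda_y$ be the segment from its first site outside $B_\rho$ to its first site
outside $B_{R+\ell}$. These segments are disjoint, each has at most $CL$ sites, and
there are at least $cR^{d-1}$ of them. By \eqref{flat}, the number of vacant sites
in $B_{R+\ell}$ is $|B_{R+\ell}|-n\le C\ell R^{d-1}$. So at least half of the
segments contain at most $v=\lceil C\ell\rceil$ vacant sites. We call these segments
\emph{good}.

\paragraph{Step 2: The cost of one tentacle.}
Consider the wave of duration $s=(n'-n)/(2n')\ge c/R$ after $T_n$. Let $N_y$ count
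its paths which start in $B_{\rho/2}$, leave $B_\rho$ at the first site of
$\Lambda_y$, and then step straight along $\Lambda_y$ to its end. By \eqref{harm},
$N_y$ is a Poisson variable with mean at least
\[
s\,|B_{\rho/2}|\,c\rho^{1-d}(2d)^{-CL}\ge e^{-CL}.
\]
Since $v\le C\ell$ and $\ell\le L$, for small $\alpha$ we get
\begin{equation}\label{cost}
P(N_y\ge v)\ge\frac{e^{-1}e^{-CLv}}{v!}\ge e^{-CL\ell}\ge R^{-C\alpha}\ge R^{-1/2}.
\end{equation}
Each path counted by $N_y$ starts at an occupied site, so it is used as an explorer.
It crosses $B_\rho$ without settling, and fills the first vacant site of $\Lambda_y$
if there is one. This is true whatever the other explorers do. So if $\Lambda_y$ is
good and $N_y\ge v$, the whole of $\Lambda_y$ is occupied at time $T_n+s$.

\paragraph{Step 3: Many attempts.}
The $N_y$ count disjoint sets of trajectories, so they are independent. They are
also independent of $A_n$. By \eqref{cost}, the conditional probability that
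$N_y<v$ for all good segments is at most $\exp(-cR^{d-3/2})$. By \eqref{clock},
$P(T_{n'}<T_n+s)\le2\exp(-cR^{d-1})$. Both bounds are summable in $R$, which proves
\eqref{goal-outer}.\qed

\section{The inner error}\label{sec-inner}
In this section $d\ge3$, and we prove the lower bound on $\delta_I$. Again
$\ell=\alpha\varphi(R)$ with $\alpha$ small. Set
\[
n=n_R,\qquad n'=\lceil\omega(R+3\ell)^d\rceil,\qquad\rho=R+2L,\qquad
{\cal H}=B_{R+\ell}\setminus A_n .
\]
We show that some site of ${\cal H}$ is still vacant at time $n'$. Counting sites
gives $|{\cal H}|\ge R^{d-1}$ for large $R$. We condition on $A_n$, and assume that
it contains $B_{R-L}$. Then ${\cal H}$ lies in the shell
$B_\rho\setminus B_{\rho-3L}$.

\paragraph{On the cost of one hole.}
Consider the wave of duration $s=2(n'-n)/n\le C\ell/R$ after $T_n$. For
$z\in{\cal H}$, let $N_z$ count its paths which start in $B_\rho$ and visit $z$
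before leaving $B_\rho$. This is a Poisson variable. By \eqref{times}, its mean
$\mu_z$ satisfies, for small $\alpha$,
\begin{equation}\label{mu}
\mu_z\le s\sum_xG_\rho(x,z)\le CsRL\le C\alpha\log R\le\tfrac18\log R .
\end{equation}

\paragraph{On pairs of holes.}
Let $\mu_{zz'}$ be the mean number of paths counted by both $N_z$ and $N_{z'}$. Then
\[
P(N_z=N_{z'}=0)=\exp(-\mu_z-\mu_{z'}+\mu_{zz'}).
\]
The Markov property at the first visit to $\{z,z'\}$ gives
$\mu_{zz'}\le(\mu_z+\mu_{z'})G_\rho(z,z')$. So \eqref{times} and \eqref{mu} yield
$\sum_{z'\in{\cal H}}\mu_{zz'}\le CL^2\log R$. Now let
\[
Y=\sum_{z\in{\cal H}}e^{\mu_z}\ind_{\{N_z=0\}} .
\]
Its mean is $|{\cal H}|$. Since $\mu_{zz'}\le\frac18\log R$, its variance is
\[
\sum_{z,z'\in{\cal H}}(e^{\mu_{zz'}}-1)\le R^{1/8}\sum_{z,z'\in{\cal H}}\mu_{zz'}
\le C|{\cal H}|R^{1/8}(\log R)^2 .
\]
As $|{\cal H}|\ge R^2$, Chebyshev's inequality gives $P(Y=0)\le R^{-3/2}$ for large
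$R$.

\paragraph{On a hole which survives the wave.}
We combine the last bound with \eqref{clock}, \eqref{sandwich} and the
Borel--Cantelli lemma. Almost surely, for large $R$, we have $T_{n'}\le T_n+s$ and
$A_{n'}\subset B_\rho$, and some $z\in{\cal H}$ has $N_z=0$. An explorer settling at
$z$ between $T_n$ and $T_{n'}$ would belong to the wave and would stay in $A_{n'}$,
so it would be counted by $N_z$. Hence $z\notin A_{n'}$. It follows that
$\delta_I(i)\ge\ell$ whenever $R+2\ell\le r_i\le R+3\ell$. As $R$ varies, these
intervals cover all large radii. This proves Theorem~\ref{th-lower} for $d\ge3$.\qed

\section{The errors in the plane}\label{sec-plane}
In this section $d=2$, and we prove both lower bounds at once. The attempts are now
indexed by poles placed around the cluster. We average the corresponding exponential
martingales, as one does for multiplicative chaos \cite{Kah}. (Exponential
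martingales also give lower bounds, for another model, in \cite{BNPS}.) Set
\[
n=n_R,\qquad n'=\lceil\pi(R-\sqrt R)^2\rceil,\qquad\ell=(\log R)^2,\qquad
\rho=R+2\ell .
\]
The wave consists of the $n-n'\le CR^{3/2}$ explorers launched between times $n'$
and $n$.

\paragraph{Step 1: An exact average over poles.}
Let $\zeta$ range over the sites of $B_{R+\ell}$ with a neighbor outside
$B_{R+\ell}$. Let $f_\zeta$ be the kernel with radius $\rho$ and pole $\zeta$. Its
depth lies in $[\ell,\ell+1]$. Let $e(\zeta)$ be the probability that the walk from
$\zeta$ leaves $B_\rho$ without returning to $B_{R+\ell}$. Decomposing at the last
visit to $B_{R+\ell}$ before $\tau_\rho$, we get
$\sum_\zeta G_\rho(x,\zeta)e(\zeta)=1$ for $x\in B_{R+\ell}$. So
$\nu(\zeta)=G_\rho(0,\zeta)e(\zeta)$ is a probability measure, and
\begin{equation}\label{average}
\sum_\zeta\nu(\zeta)f_\zeta(x)=\frac1\rho\qquad\text{for all }x\in B_{R+\ell}.
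\end{equation}

Let $\sigma$ be the first $i\ge n'$ at which $B_{r_i-L}\subset A_i\subset B_{r_i+L}$
fails. By \eqref{sandwich}, almost surely $\sigma>n$ for large $R$. Define
\[
M_\zeta(i)=\frac ni\,\Phi_i(f_\zeta),\qquad
D_\zeta(i+1)=M_\zeta(i+1)-M_\zeta(i).
\]
Let $n'\le i\le n$ with $i<\sigma$. Then every $f_\zeta$ is harmonic on $A_i$, so
$E[D_\zeta(i+1)\,|\,\F_i]=0$. Also $A_{i+1}\subset B_{R+\ell}$ and $n/i\le2$. From
Lemma~\ref{lem-kernel}(d) and (a),
\begin{equation}\label{plane1}
|M_\zeta(i)|\le CL\le C\log R,\qquad|D_\zeta(i+1)|\le C .
\end{equation}
From \eqref{increment} and \eqref{average},
\begin{equation}\label{plane2}
\sum_\zeta\nu(\zeta)M_\zeta(i)=0,\qquad
\sum_\zeta\nu(\zeta)|D_\zeta(i+1)|\le\frac4\rho .
\end{equation}

\paragraph{Step 2: One attempt succeeds.}
Fix a constant $\lambda\ne0$, of either sign, so small that \eqref{plane1} implies
$|\lambda M_\zeta(i)|\le\frac18\log R$ and $|\lambda D_\zeta(i+1)|\le\frac12$. For
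$n'\le i\le n$, let
\[
Z_\zeta(i)=e^{\lambda M_\zeta(n')}\prod_{j=n'+1}^{\min(i,\sigma)}
\big(1+\lambda D_\zeta(j)\big),\qquad W(i)=\sum_\zeta\nu(\zeta)Z_\zeta(i).
\]
These are positive martingales. For $i<\sigma$ we have
$Z_\zeta(i)\le e^{\lambda M_\zeta(i)}\le R^{1/8}$. By \eqref{plane2}, the increments
of $W$ are therefore at most $CR^{-7/8}$ in absolute value. There are at most
$CR^{3/2}$ of them, so Azuma's inequality gives
\[
P\big(W(n)\le W(n')-1/2\big)\le\exp(-cR^{1/4}).
\]
On $\{\sigma>n'\}$, Jensen's inequality and \eqref{plane2} give $W(n')\ge1$. Hence
almost surely, for large $R$, some pole $\zeta$ satisfies $Z_\zeta(n)\ge1/2$. Since
$\log(1+y)\le y-y^2/4$ for $|y|\le1/2$, this pole satisfies
\begin{equation}\label{plane3}
\lambda\Phi_n(f_\zeta)\ge\frac{\lambda^2}4\sum_{j=n'+1}^nD_\zeta(j)^2-\log2 .
\end{equation}

\paragraph{Step 3: Every scale contributes.}
Assume that $\sigma>n$. By \eqref{plane1}, the average of $f_\zeta$ over $A_i$ is at
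most $2/\rho$ for $n'\le i\le n$. So \eqref{increment} gives
\[
\sum_{j=n'+1}^nD_\zeta(j)^2\ge\frac12\sum_{x\in A_n\setminus A_{n'}}f_\zeta(x)^2
-\frac{4(n-n')}{\rho^2},
\]
and the last term tends to $0$. The set $A_n\setminus A_{n'}$ contains all sites
with $R-\sqrt R+L+1\le\|x\|<R-L$. Let $t$ range over the powers of $2$ in
$[4(\ell+1),\sqrt R/2]$. The balls $B((\rho-t)\zeta/\|\zeta\|,t/4)$ are disjoint and
lie in this annulus. By Lemma~\ref{lem-kernel}(c), each contributes at least $c$ to
the sum of $f_\zeta^2$. There are at least $c\log R$ of them, so
\begin{equation}\label{plane4}
\sum_{j=n'+1}^nD_\zeta(j)^2\ge c\log R\qquad\text{for every pole }\zeta .
\end{equation}

\paragraph{Step 4: From kernels to errors.}
Use \eqref{plane3} and \eqref{plane4} once with $\lambda>0$ and once with
$\lambda<0$. Almost surely, for large $R$, there are poles $\zeta_+$ and $\zeta_-$
with
\[
\Phi_n(f_{\zeta_+})\ge c\log R,\qquad\Phi_n(f_{\zeta_-})\le-c\log R .
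\]
On the other hand, kernels are nonnegative, and $A_n$ lies between the balls of
radii $r_n-\delta_I(n)^+$ and $r_n+\delta_O(n)^++1$. By Lemma~\ref{lem-kernel}(d),
for every pole,
\[
-C(\delta_I(n)^++1)\le\Phi_n(f_\zeta)\le C(\delta_O(n)^++1).
\]
So $\delta_I(n_R)$ and $\delta_O(n_R)$ are both at least $c\log R$. Finally, for
$n_R\le i\le n_{R+1}$ we have $\delta_O(i)\ge\delta_O(n_R)-2$ and
$\delta_I(i)\ge\delta_I(n_{R+1})-2$. This completes the proof of
Theorem~\ref{th-lower}.\qed

\section{Proof of Proposition~\ref{prop-modes}}\label{sec-modes}
By \eqref{increment}, the variables
\[
\xi_{i+1}=\frac{p(x_{i+1})-\bar p_i}{i+1}\,\ind_{\{A_i\subset B_{2r_i}\}}
\]
are martingale differences, and $|\xi_{i+1}|\le C_p\,i^{k/d-1}$ for a constant $C_p$
depending on $p$. By Theorem~\ref{th-old}, almost surely
$\bar p_n-\sum_{i<n}\xi_{i+1}$ is eventually constant. If $2k<d$, the martingale
$\sum_{i<n}\xi_{i+1}$ is bounded in $L^2$, which gives (i).

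Now let $2k\ge d$. The homogeneous part of degree $k$ of $p$ is harmonic on $\R^d$,
so it has mean zero on the unit ball. Riemann sums and Theorem~\ref{th-old} then
give, almost surely, $\bar p_n=o(r_n^k)$ and
$\sum_{i\le n}p(x_i)^2\sim v_p\sum_{i\le n}r_i^{2k}$. Hence
$\sum_{i<n}(p(x_{i+1})-\bar p_i)^2$ has the same equivalent. Summing by parts
against the decreasing weights $(i+1)^{-2}$, we obtain almost surely
\[
\sum_{i<n}\xi_{i+1}^2\sim v_p\sum_{i\le n}\frac{r_i^{2k}}{i^2}\sim s_n^2:=
\begin{cases}
\dfrac{v_p}{\omega}\log n&\text{if }2k=d,\\[2ex]
\dfrac{d\,v_p}{2k-d}\,\dfrac{r_n^{2k}}n&\text{if }2k>d .
\end{cases}
\]
In both cases $s_n\to\infty$, and $\max_{i<n}|\xi_{i+1}|/s_n$ is bounded by a
deterministic sequence tending to $0$. Under these conditions, the martingale
central limit theorem \cite[Theorem 3.2]{HH} states that
$s_n^{-1}\sum_{i<n}\xi_{i+1}$ converges in law to ${\cal N}(0,1)$. This gives (ii)
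and (iii).\qed

\end{document}
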